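\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}

\title{The number of triangulations of a point set\\ in fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A triangulation of a finite set $P\subset\R^d$ is a geometric simplicial complex with vertices in $P$ that covers the convex hull of $P$. We prove that for every $d\ge3$ the largest number of triangulations of $n$ points in $\R^d$ is $2^{\Theta(n^{\lceil d/2\rceil})}$. The same estimate holds for the number of geodesic $d$-spheres with $n$ vertices.

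The main step is the lower bound for $d=2k-1$, where the best known exponent, due to Nevo, Santos and Wilson, was $n^{k-1+1/k}$. In $\R^3$ we raise $n^{3/2}$ to $n^2$. For even $d$ the task is to remove a logarithm from the upper bound, and we do so with a crossing argument and a theorem of Adiprasito.

The construction resembles the encoding with which Mubayi and Wang counted hypergraphs without cycles: a complete partite hypergraph is colored with few colors, and each color serves as an extra vertex. We place such a hypergraph in space so that each of its subgraphs is cut out by a triangulation.
\end{abstract}

\section{Introduction}

A basic enumeration problem in discrete geometry asks in how many ways the convex hull of $n$ points can be cut into simplices spanned by those points. In the plane a triangulation has $O(n)$ edges, so there are at most $2^{O(n\log n)}$ triangulations. Ajtai, Chv\'atal, Newborn and Szemer\'edi~\cite{ACNS} proved their crossing lemma in order to remove the logarithm, and later work has concentrated on the base of the exponential (see for example~\cite{SS}). In higher dimensions even the order of magnitude of the exponent has been open; see~\cite[Section~8.4]{DRS} and~\cite{NSW}.

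\begin{definition}
Let $\tr_d(n)$ be the maximum number of triangulations of a set of $n$ points in $\R^d$. A simplicial $d$-sphere is \emph{geodesic} if it can be realized as a complete simplicial fan in $\R^{d+1}$. Let $g_d(n)$ be the number of isomorphism types of geodesic $d$-spheres with $n$ vertices.
\end{definition}

By the Upper Bound Theorem~\cite{St}, these complexes have $O(n^{\lceil d/2\rceil})$ facets, so both functions are at most $2^{O(n^{\lceil d/2\rceil}\log n)}$. Dey~\cite{Dey} proved the bound $2^{O(n^{\lfloor d/2\rfloor+1})}$, which is better for odd $d$, and gave evidence that the exponent should be $n^{d/2}$ for even $d$.

Lower bounds have come from the problem of counting spheres. Goodman and Pollack~\cite{GP} showed that there are only $2^{O(n\log n)}$ polytopes in a fixed dimension. In contrast, Kalai~\cite{Ka} constructed $2^{\Omega(n^{\lfloor d/2\rfloor})}$ simplicial $d$-spheres, and his method gives as many triangulations of the cyclic polytope~\cite[Theorem~6.1.22]{DRS}. Pfeifle and Ziegler~\cite{PZ} found $2^{\Omega(n^{5/4})}$ spheres of dimension three, and Nevo, Santos and Wilson~\cite{NSW} found $2^{\Omega(n^k)}$ spheres of dimension $2k-1$. These last two constructions are topological. With straight simplices, Nevo, Santos and Wilson reached the exponent $n^{k-1+1/k}$. For $k\ge2$ this left the gaps
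\begin{align*}
\Omega(n^{k-1+1/k})&\le\log\tr_{2k-1}(n)\le O(n^k),\\
\Omega(n^k)&\le\log\tr_{2k}(n)\le O(n^k\log n),
\end{align*}
and the same gaps for $g_d(n)$. We close both.

\begin{theorem}[Main Result]\label{Main}
For every fixed $d\ge3$,
$$\tr_d(n)=2^{\Theta(n^{\lceil d/2\rceil})}\qquad\text{and}\qquad g_d(n)=2^{\Theta(n^{\lceil d/2\rceil})}.$$
\end{theorem}

In particular, $n$ points in $\R^3$ can have $2^{\Omega(n^2)}$ triangulations, where $2^{\Omega(n^{3/2})}$ was known. For odd $d$ our point sets are in general position, and the triangulations we count use all the points.

The odd case is the main contribution, and the construction for it is elementary. In the even case, Dey~\cite{Dey} and Dey and Shah~\cite{DS} already saw that counting crossings would suffice, given a sharp bound on the size of a noncrossing family of simplices. Adiprasito~\cite{Ad} has since proved such a bound, and we only supply the short deduction.

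Our construction resembles an idea of Mubayi and Wang~\cite{MW}. To count $r$-graphs without a loose cycle, they describe an $r$-graph by edge-colored $(r-1)$-graphs, the color of an edge being its missing vertex. They then work inside complete partite pieces, which have many edges but need few vertices and few colors. They use this economy to prove an upper bound, and a similar economy appears in our lower bound. We color the complete $k$-partite $k$-graph by the sum of the indices and turn each color into a point. This produces $\Omega(n^k)$ simplices on $n$ points, and we arrange that they can be switched on and off independently.

The switching is done as in the topological construction of~\cite{NSW}. One takes a join of $k$ paths, removes diagonal slabs from it, and fills each hole with a cone. For the cones to be straight, the holes must be star-shaped. A long diagonal slab is not star-shaped when the paths lie on lines~\cite[Section~4]{NSW}, and this obstacle led to the exponent $k-1+1/k$. The new ingredient here is a placement of the paths on exponential curves, for which suitable slabs of bounded thickness are star-shaped. Rapidly growing coordinates, which reduce signs to comparisons of exponents, are a familiar device from tropical geometry and from the stretched grid of~\cite{BMN}.

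\subsection{Definitions and notation}

We write $[n]=\{1,\dots,n\}$. Logarithms are binary, and implied constants depend only on the dimension unless we say otherwise.

We borrow the following language from~\cite{MW}. A \emph{$k$-graph} is a family of $k$-sets, called edges, and $K_{m:k}$ is the complete $k$-partite $k$-graph with parts of size $m$. Suppose that $\chi$ assigns to each edge $e$ of a $k$-graph $K$ a \emph{color} $\chi(e)\notin e$. The \emph{extension} of a subgraph $G\subset K$ is the $(k+1)$-graph $G^*=\{e\cup\{\chi(e)\}:e\in G\}$.

Simplices are identified with their vertex sets, so an \emph{$i$-face} has $i+1$ elements. A \emph{triangulation} of a finite, affinely spanning set $P\subset\R^d$ is a geometric simplicial complex with vertices in $P$ and union $\conv P$. It is \emph{full} if every point of $P$ is a vertex. Its $d$-faces are \emph{facets} and its $(d-1)$-faces are \emph{walls}. If $F$ is a wall of a facet $\sigma$, the \emph{inner side} of $F$ with respect to $\sigma$ is the open halfspace, bounded by the hyperplane through $F$, that contains the remaining vertex of $\sigma$. Points of $\R^d$ are in \emph{general position} if any $d+1$ of them are affinely independent, and vectors of $\R^{d+1}$ are if any $d+1$ of them are linearly independent.

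\section{Proof of the main result}

Here we state the construction (Theorem~\ref{Shatter}), prove two lemmas for the upper bounds, and deduce Theorem~\ref{Main}.

\subsection{Main technical statement}

\begin{theorem}\label{Shatter}
Let $k\ge2$, $m\ge1$ and $n\ge12k^3m$. There are a set $P$ of $n$ points in general position in $\R^{2k-1}$, a copy $K$ of $K_{m:k}$ with vertices in $P$, and a coloring of $K$ by at most $km$ other points of $P$, with the following property. For every $G\subset K$ there is a full triangulation $T_G$ of $P$ such that
$$T_G\cap K^*=G^*.$$
\end{theorem}

Since $K$ has $m^k$ edges, $P$ has at least $2^{m^k}$ full triangulations. Sections 3--6 contain the proof.

\subsection{Recovering a triangulation from its middle faces}

It is convenient to treat point sets and spheres together. Let $V$ be a set of vectors in $\R^{d+1}$. Two disjoint sets $F,F'\subset V$, one of which may be empty, \emph{cross} if $0\in\conv(F\cup(-F'))$. A \emph{fan} on $V$ is a simplicial complex with vertices in $V$ in which no two disjoint faces cross. Equivalently, no vector can be written in two ways as a nonnegative combination supported on a face, so this is the usual notion of a simplicial fan. Its \emph{support} is the union of the cones spanned by its faces, and it is \emph{complete} if the support is $\R^{d+1}$.

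The triangulations of $P\subset\R^d$ are fans on $\{(p,1):p\in P\}$, all with the same support. Not crossing is an open condition, so a fan remains a fan under small perturbations of $V$.

\begin{lemma}[Dey~\cite{Dey}; see also {\cite[Lemma~8.4.1]{DRS}}]\label{Skeleton}
Two fans on $V\subset\R^{d+1}$ with the same support and the same faces of dimension at most $\lfloor d/2\rfloor$ are equal.
\end{lemma}

\begin{proof}
Call the fans $T$ and $T'$, and suppose that $\sigma\in T\setminus T'$. The sum of the vectors of $\sigma$ is also a nonnegative combination supported on a face of $T'$. Subtracting the two expressions gives crossing faces $F\in T$ and $F'\in T'$. By Carath\'eodory's theorem we may assume that $|F|+|F'|\le d+2$. The smaller face then has at most $\lfloor d/2\rfloor+1$ vertices, so it lies in both fans. Hence one of the fans contains a crossing pair, a contradiction.
\end{proof}

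\subsection{Counting noncrossing families in even dimension}

The following inequality was known as the Gr\"unbaum--Kalai--Sarkaria conjecture. We use it only for the upper bound when $d$ is even. Let $f_i$ denote the number of $i$-faces.

\begin{theorem}[Adiprasito~\cite{Ad}; see also~\cite{AP}]\label{GKS}
If a $k$-dimensional simplicial complex has a piecewise linear embedding in $\R^{2k}$, then $f_k\le(k+2)f_{k-1}$.
\end{theorem}

This applies to every $k$-dimensional complex that is a fan in $\R^{2k+1}$. Indeed, intersect its cones with the boundary of a simplex around the origin. The result is a polyhedral complex in a piecewise linear $2k$-sphere. It is isomorphic to a subdivision of the given complex, and it misses a point of the sphere.

\begin{lemma}\label{Even}
Let $k\ge2$ and let $V$ be a set of $n$ vectors in $\R^{2k+1}$. At most $2^{O(n^k)}$ families occur as the set of $k$-faces of a fan on $V$.
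\end{lemma}

\begin{proof}
There are finitely many fans on $V$, so we can perturb $V$ into general position without losing any. Crossing sets now have at least $2k+2$ elements in total. Therefore a family of $(k+1)$-sets generates a fan if and only if no two disjoint members cross.

Put $N_0=2(k+2)n^k$. Let $\mathcal A$ be a family of $N>N_0$ sets of size $k+1$, with $X$ crossing pairs. Keep each vector independently with probability $\theta=N_0/N$, and delete one member from each surviving crossing pair. Applying Theorem~\ref{GKS} to what remains and taking expectations gives
$$\theta^{k+1}N-\theta^{2k+2}X\le(k+2)\theta^kn^k=\half\theta^{k+1}N.$$
Thus $2X/N\ge\theta^{-k-1}$, and some member of $\mathcal A$ crosses at least $(N/N_0)^2$ others.

We encode a noncrossing family $\mathcal F$ by the method of Kleitman and Winston~\cite{KW}. Initially $\mathcal A$ consists of all $(k+1)$-subsets of $V$. While $|\mathcal A|>N_0$, take the member of $\mathcal A$ that crosses the most others, breaking ties by a fixed order. Record whether it lies in $\mathcal F$, and delete it from $\mathcal A$. If the answer is yes, also delete all members that cross it. At the end, record $\mathcal F\cap\mathcal A$ using at most $N_0$ bits. The record determines $\mathcal F$.

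For $i\ge0$, let phase $i$ consist of the steps that begin with $2^iN_0<|\mathcal A|\le2^{i+1}N_0$. It has at most $2^iN_0$ steps. Each yes in this phase deletes more than $4^i$ sets, so the answer is yes at most $b_i=\lceil2^{-i}N_0\rceil$ times. Given the earlier phases, the number of possible records of phase $i$ is therefore at most
$$\sum_{b\le b_i}\binom{2^iN_0}{b}\le(3\cdot4^i)^{b_i}.$$
There are $O(\log n)$ phases, so the logarithm of the total number of records is at most $N_0+\sum_i(2^{-i}N_0+1)(2i+2)=O(n^k)$.
\end{proof}

\subsection{Proof of Theorem~\ref{Main}}

Let $k=\lceil d/2\rceil\ge2$. For odd $d$, Theorem~\ref{Shatter} with $m=\lfloor n/(12k^3)\rfloor$ gives $n$ points with $2^{\Omega(n^k)}$ full triangulations. Taking a pyramid over such a set gives the same bound for even $d$.

Let $T$ be a full triangulation of $P\subset\R^d$, viewed as a fan, and let $o$ be an interior point of $\conv P$. Joining the boundary of $T$ to the vector $-(o,1)$ gives a geodesic sphere with $|P|+1$ labeled vertices, from which $T$ can be read off. An isomorphism type on $n$ vertices has at most $n!=2^{o(n^k)}$ labelings. Hence $g_d(n)\ge2^{\Omega(n^k)}$.

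For the upper bounds, fix $n$ vectors in $\R^{d+1}$ and consider the pure $d$-dimensional complexes that are fans on them with a given support. By Lemma~\ref{Skeleton}, each is determined by its $\lfloor d/2\rfloor$-faces. So there are at most $2^{\binom nk}$ of them if $d=2k-1$, and at most $2^{O(n^k)}$ if $d=2k$, by Lemma~\ref{Even}. This bounds $\tr_d(n)$.

Finally, after a perturbation, every geodesic sphere is a fan on vectors in general position. For such vectors, crossing is determined by the signs of the $(d+1)\times(d+1)$ determinants, and there are $2^{O(n\log n)}$ possible sign patterns~\cite{GP}. Choose one configuration for each pattern. Every geodesic sphere is a fan on one of these, and this fan is complete because an embedding of $S^d$ in $S^d$ is onto. Hence $g_d(n)\le2^{O(n\log n)}\cdot2^{O(n^k)}=2^{O(n^k)}$. \qed

\section{Proof of Theorem~\ref{Shatter}}

Fix $k\ge2$, and let $\delta_1,\dots,\delta_k$ be the unit vectors of $\Z^k$. The facets of a join of $k$ paths are indexed by a box in $\Z^k$, and those indexed by $j$ and $j\pm\delta_s$ share a wall. Each color will be a point $a_z$ indexed by an integer $z$. The following digraph will tell us on which side of each wall this point lies.

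\begin{definition}\label{Digraph}
Fix $z\in\Z$. For $j\in\Z^k$ put
$$x_0=0,\qquad x_r=j_1+\dots+j_r\quad(1\le r<k),\qquad x_k=j_1+\dots+j_k-z,$$
and for $s\in[k]$ put
$$\lambda_s=\min_{0\le r<s}(x_r+s-1-r),\qquad \rho_s=\min_{s\le r\le k}(x_r+r-s).$$
The digraph $D_z$ on $\Z^k$ has an arc from $j$ to $j+\delta_s$ if $\rho_s<\lambda_s$, and an arc from $j$ to $j-\delta_s$ if $\lambda_s<\rho_s$.
\end{definition}

We need three lemmas. The first realizes these digraphs geometrically.

\begin{lemma}\label{Realize}
Let $L\ge1$ be an integer and let $Z\subset\Z$ be finite. Put $B=\{-L,\dots,L\}^k$ and $U=\{-L-\half,-L+\half,\dots,L+\half\}$. There are points $p_s(u)$, for $s\in[k]$ and $u\in U$, and $a_z$, for $z\in Z$, together in general position in $\R^{2k-1}$, with the following properties.
\begin{itemize}
\item[(i)] There is a triangulation $T_0$ of $P_0=\{p_s(u):s\in[k],u\in U\}$ that has among its facets all the sets
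$$\sigma(j)=\{p_s(j_s-\half),\,p_s(j_s+\half):s\in[k]\},\qquad j\in B.$$
\item[(ii)] Let $j\in B$, $s\in[k]$, $\eps\in\{-1,1\}$ and $z\in Z$. If $D_z$ has no arc from $j$ to $j+\eps\delta_s$, then $a_z$ lies on the inner side, with respect to $\sigma(j)$, of the wall
$$F(j,s,\eps)=\sigma(j)\setminus\{p_s(j_s-\eps/2)\}.$$
\end{itemize}
\end{lemma}

Note that $F(j,s,\eps)$ is the wall shared by $\sigma(j)$ and $\sigma(j+\eps\delta_s)$ when both are defined. The second lemma finds a finite, thin set that no arc leaves. Write $\Sigma j=j_1+\dots+j_k$.

\begin{lemma}\label{Closed}
Let $z$ and $M\ge0$ be integers. Put $M_0=M_k=0$ and $M_r=M$ for $0<r<k$. With $x_r$ as in Definition~\ref{Digraph}, let $H_z$ be the set of all $j\in\Z^k$ such that
\begin{equation}\label{hole}
x_r-x_q\le M_r+|r-q|\qquad\text{for all }0\le q,r\le k.
\end{equation}
\begin{itemize}
\item[(i)] If $j\in H_z$, then $|\Sigma j-z|\le k$, $|j_k-z|\le M+1$, and $|j_s|\le M+1$ for $s<k$.
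\item[(ii)] If $j\in H_z$ and $D_z$ has an arc from $j$ to $j'$, then $j'\in H_z$ and $\Sigma j'<z+k$.
\end{itemize}
\end{lemma}

The third lemma is the standard operation of refilling a star-shaped cavity. For a set $H$ of facets of a triangulation, let $\partial H$ be the set of walls that lie in exactly one member of $H$. The inner side of such a wall is taken with respect to that member.

\begin{lemma}\label{Cavity}
Let $H$ be a nonempty set of facets of a triangulation $T$ of $P\subset\R^d$. Suppose that a point $a$ lies on the inner side of every wall in $\partial H$. Then replacing the facets in $H$ by the facets $F\cup\{a\}$, $F\in\partial H$, gives a triangulation of $P\cup\{a\}$.
\end{lemma}

The lemmas are proved in the next three sections. We first deduce the theorem from them.

\medskip
\noindent{\bf Proof of Theorem~\ref{Shatter}.}
Put
$$W=2k+1,\qquad M=Wkm,\qquad L=2M+1,\qquad Z=\{Wi-k:k\le i\le km\},$$
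and apply Lemma~\ref{Realize}. The number of points obtained is at most $k(4M+4)+km\le12k^3m$.

The elements of $Z$ lie in $[0,M]$ and are at least $2k+1$ apart. By Lemma~\ref{Closed}(i), the sets $H_z$ with $z\in Z$ are therefore pairwise disjoint subsets of $B$, and none of their members has a coordinate equal to $-L$.

Let $K$ be the complete $k$-partite $k$-graph with parts $\{p_s(Wi+\half):i\in[m]\}$, $s\in[k]$. For an edge $e=\{p_s(Wi_s+\half):s\in[k]\}$, define
$$j(e)=(Wi_1,\dots,Wi_k),\qquad z(e)=\Sigma j(e)-k\in Z,\qquad \chi(e)=a_{z(e)}.$$
We have $j(e)\in H_{z(e)}$. Indeed, for this pair $j,z$ we have $x_0=0$, $x_k=k$, and $q\le x_q\le M$ for all $q$. These bounds give~\eqref{hole} in each of the cases $r=0$, $r=k$ and $0<r<k$.

Now fix $G\subset K$. For $z\in Z$ let
$$H_z(G)=H_z\setminus\{j(e):e\in K\setminus G,\ z(e)=z\},$$
and identify this set with the corresponding set of facets $\sigma(j)$ of $T_0$. Only vectors with $\Sigma j=z+k$ have been removed. Hence $H_z(G)$ contains $(0,\dots,0,z)$, and by Lemma~\ref{Closed}(ii) no arc of $D_z$ leaves it. Every wall in $\partial H_z(G)$ has the form $F(j,s,\eps)$ with $j\in H_z(G)$ and $j+\eps\delta_s\notin H_z(G)$. By Lemma~\ref{Realize}(ii), the point $a_z$ lies on its inner side.

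Since the sets $H_z(G)$ are disjoint, we can apply Lemma~\ref{Cavity} to them one after another, starting from $T_0$. Call the result $T_G$. Every $a_z$ is a vertex of $T_G$. So is every $p_s(u)$, because it lies in some $\sigma(j)$ with $j_q=-L$ for an index $q\ne s$, and this facet is never removed.

Let $e\in K$ and $z=z(e)$. The set $e\cup\{a_z\}$ is a face of $T_G$ exactly when $e$ lies in a wall in $\partial H_z(G)$. Now $e\subset\sigma(j)$ if and only if $j\in j(e)+\{0,1\}^k$. Among these vectors only $j(e)$ belongs to $H_z$, since the others have $\Sigma j>z+k$. If $e\notin G$, then no member of $H_z(G)$ contains $e$, so $e\cup\{a_z\}\notin T_G$. If $e\in G$, then exactly one member does. In that case the wall $F(j(e),1,1)$, which contains $e$, lies in $\partial H_z(G)$, so $e\cup\{a_z\}\in T_G$. Thus $T_G\cap K^*=G^*$.

To reach exactly $n$ points, add points in general position inside $\sigma(-L,\dots,-L)$, which is a facet of every $T_G$. Insert them one at a time, each time subdividing the facet that contains the new point. This does not change $T_G\cap K^*$. \qed

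\section{Proof of Lemma~\ref{Realize}}

\subsection{The coordinates}

Let $v_0,\dots,v_k,w_1,\dots,w_{k-1}$ be a basis of $\R^{2k}$, and put $w_0=w_k=0$. For a large real number $t$, define
\begin{align*}
p_s(u)&=v_{s-1}+(u+\sqrt t)\,w_{s-1}+t^u\bigl(v_s+(u-\sqrt t)\,w_s\bigr),\\
a_z&=v_0+\dots+v_{k-1}+t^zv_k.
\end{align*}
The $v$-coordinates of each of these vectors have positive sum. At the end we will divide each vector by this sum, which puts all of them in one affine space of dimension $2k-1$ and changes the sign of no linear functional.

A linear functional $\psi$ on $\R^{2k}$ is described by the affine functions $A_r(\xi)=\psi(v_r+\xi w_r)$, $0\le r\le k$. These are arbitrary, except that $A_0$ and $A_k$ are constant. We have
\begin{align}
\psi(p_s(u))&=A_{s-1}(u+\sqrt t)+t^uA_s(u-\sqrt t),\label{onp}\\
\psi(a_z)&=A_0(0)+\dots+A_{k-1}(0)+t^zA_k(0).\label{ona}
\end{align}

In this section $k$, $L$ and $Z$ are fixed and $t\to\infty$. We write $X\asymp t^\gamma$ if $X/t^\gamma$ lies between two positive constants for all large $t$; the constants may depend on $k$, $L$ and $Z$. We will need only finitely many inequalities, so one large $t$ serves for all of them. An affine function $A$, depending on $t$, is called
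\begin{itemize}
\item \emph{positive of order $\gamma$} if $A(0)\asymp t^\gamma$ and $A(u-\sqrt t)\asymp t^\gamma$ for all $u\in U$;
\item \emph{negative of order $\gamma$} if $-A(0)\asymp t^\gamma$ and $-A(u+\sqrt t)\asymp t^\gamma$ for all $u\in U$.
\end{itemize}
For an integer $i$ with $|i|\le L$, an ordered pair $(A,A')$ of affine functions is \emph{matched at $i$} if
\begin{equation}\label{match}
A(u+\sqrt t)+t^uA'(u-\sqrt t)=0\qquad\text{for }u=i\pm\half.
\end{equation}
Either function of a matched pair can be prescribed, and it determines the other.

\begin{claim}\label{Step}
Let $(A,A')$ be matched at $i$.
\begin{itemize}
\item[(a)] If $A'$ is positive of order $\gamma$, then $A$ is positive of order $\gamma+i+1$. Moreover, for large $t$, the slope of $A$ is negative and the left side of~\eqref{match} is positive for all $u\in U\setminus\{i\pm\half\}$.
\item[(b)] If $A$ is negative of order $\gamma$, then $A'$ is negative of order $\gamma-i+1$.
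\end{itemize}
\end{claim}

\begin{proof}
(a) Let $h(u)=t^uA'(u-\sqrt t)\asymp t^{\gamma+u}$ and $\Delta=h(i+\half)-h(i-\half)\asymp t^{\gamma+i+1/2}$. By~\eqref{match},
$$A(\xi)=-h(i-\half)+\Delta\cdot(\sqrt t+i-\half-\xi).$$
The slope is $-\Delta<0$. The last bracket is $\sqrt t+O(1)$ at $\xi=0$, and $2\sqrt t+O(1)$ at $\xi=u-\sqrt t$. Since $h(i-\half)=O(\Delta)$, the function $A$ is positive of order $\gamma+i+1$.

For large $t$ we have $h(u+1)>2h(u)>0$ whenever $u,u+1\in U$, so $h$ is strictly convex on $U$. The left side of~\eqref{match} is $h$ minus its secant through the consecutive points $i\pm\half$. It is therefore positive at all other points of $U$.

(b) Let $h(u)=-t^{-u}A(u+\sqrt t)\asymp t^{\gamma-u}$ and $\Delta=h(i-\half)-h(i+\half)\asymp t^{\gamma-i+1/2}$. By~\eqref{match},
$$A'(\xi)=h(i-\half)-\Delta\cdot(\xi+\sqrt t-i+\half).$$
The last bracket is $\sqrt t+O(1)$ at $\xi=0$, and $2\sqrt t+O(1)$ at $\xi=u+\sqrt t$. Again $h(i-\half)=O(\Delta)$, so $A'$ is negative of order $\gamma-i+1$.
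\end{proof}

\subsection{The walls}

Fix $j\in B$, $s\in[k]$ and $\eps\in\{-1,1\}$. Put $u_0=j_s+\eps/2$ and $y_r=j_1+\dots+j_r$, with $y_0=0$. We construct a functional $\psi$ that vanishes on $F(j,s,\eps)$, working from both ends of the sequence $A_0,\dots,A_k$ toward the index $s$.

Start with the constant $A_0=-t^{1-s}$, and for $r=1,\dots,s-1$ choose $A_r$ so that $(A_{r-1},A_r)$ is matched at $j_r$. By Claim~\ref{Step}(b),
\begin{equation}\label{left}
A_r\text{ is negative of order }-(y_r+s-1-r)\qquad(0\le r<s).
\end{equation}
Next start with the constant $A_k=1$, and for $r=k,\dots,s+1$ choose $A_{r-1}$ so that $(A_{r-1},A_r)$ is matched at $j_r$. By Claim~\ref{Step}(a) these functions are positive, and the order of $A_{r-1}$ exceeds that of $A_r$ by $j_r+1$. Multiply $A_s,\dots,A_k$ by the common positive factor that makes
$$A_{s-1}(u_0+\sqrt t)+t^{u_0}A_s(u_0-\sqrt t)=0.$$
The order of $A_s$ is now $-y_{s-1}-u_0=-y_s-\eps/2$, and hence
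\begin{equation}\label{right}
A_r\text{ is positive of order }-(y_r+r-s)-\eps/2\qquad(s\le r\le k).
\end{equation}

By~\eqref{onp}, the resulting functional $\psi$ vanishes on $F(j,s,\eps)$. The remaining vertex of $\sigma(j)$ is $p_s(u_0-\eps)$. At this vertex, \eqref{onp} consists of a negative term of size $\asymp t^{-y_{s-1}}$ and a positive term of size $\asymp t^{-y_{s-1}-\eps}$. So $\psi$ has sign $-\eps$ there. As $s$ and $\eps$ are arbitrary, this also shows that the $2k$ vectors of $\sigma(j)$ are linearly independent.

Let $z\in Z$. Recall that $x_r=y_r$ for $r<k$ and $x_k=y_k-z$. Substituting \eqref{left} and~\eqref{right} into~\eqref{ona} gives
$$\psi(a_z)=S^+-S^-,\qquad\text{where}\quad S^+\asymp t^{-\rho_s-\eps/2}\quad\text{and}\quad S^-\asymp t^{-\lambda_s}.$$
Suppose that $D_z$ has no arc from $j$ to $j+\eps\delta_s$. If $\eps=1$, this means that $\lambda_s\le\rho_s$, and so $\psi(a_z)<0$. If $\eps=-1$, it means that $\rho_s\le\lambda_s$, and so $\psi(a_z)>0$. In both cases $\psi(a_z)$ has sign $-\eps$, the same as at the remaining vertex. This gives (ii).

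\subsection{The triangulation}

Define heights on $P_0$ by $\omega(p_1(u))=u+\sqrt t$ and $\omega(p_s(u))=0$ for $s>1$. Fix $j\in B$. Start with $A_k=1$, and for $r=k,\dots,1$ choose $A_{r-1}$ so that $(A_{r-1},A_r)$ is matched at $j_r$. By Claim~\ref{Step}(a), $A_0$ has negative slope. Multiply all the functions by a common positive factor to make this slope $-1$.

Let $\psi_j$ be the functional described by the constant $A_0(0)$ and the functions $A_1,\dots,A_k$. For all $s\in[k]$ and $u\in U$,
$$\psi_j(p_s(u))-\omega(p_s(u))=A_{s-1}(u+\sqrt t)+t^uA_s(u-\sqrt t).$$
By Claim~\ref{Step}(a), we have $\psi_j=\omega$ on $\sigma(j)$ and $\psi_j>\omega$ on $P_0\setminus\sigma(j)$.

Fix a large $t$, and divide each vector, together with its height if it has one, by the sum of its $v$-coordinates. We obtain points of $\R^{2k-1}$ such that, when $P_0$ is lifted to the heights $\omega$, every $\sigma(j)$ is a simplicial upper facet of the lifted convex hull. This property and (ii) are expressed by finitely many strict inequalities, so they survive a small generic perturbation of the points and heights. After the perturbation the points are in general position and all upper facets are simplices. The projections of the upper facets form the required triangulation $T_0$. \qed

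\section{Proof of Lemma~\ref{Closed}}

Taking $\{q,r\}=\{0,k\}$ in~\eqref{hole} gives $|x_k|\le k$, and taking $\{q,r\}=\{s-1,s\}$ gives $|x_s-x_{s-1}|\le M+1$. This is (i).

For (ii), all quantities are evaluated at $j$. Each difference $x_r-x_q$ changes by at most one along an arc. We show that if it increases, then at $j$ it satisfies
\begin{equation}\label{slack}
x_r-x_q\le M_r+|r-q|-2.
\end{equation}

Suppose first that $j'=j+\delta_s$, so that $\rho_s\le\lambda_s-1$. The difference increases exactly when $q<s\le r$. Choose $\ell\ge s$ with $\rho_s=x_\ell+\ell-s$. Since $\lambda_s\le x_q+s-1-q$, we get
$$x_\ell-x_q\le2s-2-\ell-q.$$
By~\eqref{hole}, we also have $x_r-x_\ell\le M_r+(r-s)+(\ell-s)$. The sum of these two inequalities is~\eqref{slack}.

Suppose next that $j'=j-\delta_s$, so that $\lambda_s\le\rho_s-1$. The difference increases exactly when $r<s\le q$. Choose $\ell<s$ with $\lambda_s=x_\ell+s-1-\ell$. Since $\rho_s\le x_q+q-s$, we get
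$$x_\ell-x_q\le\ell+q-2s.$$
By~\eqref{hole}, we also have $x_r-x_\ell\le M_r+(s-1-r)+(s-1-\ell)$. The sum is again~\eqref{slack}.

It follows that $j'\in H_z$. In the first case, \eqref{slack} with $r=k$ and $q=0$ gives $\Sigma j\le z+k-2$, and so $\Sigma j'<z+k$. In the second case, $\Sigma j'<\Sigma j\le z+k$. \qed

\section{Proof of Lemma~\ref{Cavity}}

Let $X$ be the union of the closed simplices in $H$, and let $Y$ be the union of the closed walls in $\partial H$. The hypothesis on $a$ holds for all points of some open ball $O$ around $a$.

Take $a'\in O$ on none of the hyperplanes spanned by walls of $T$, and take $y$ in the interior of $X$ such that the segment from $a'$ to $y$ meets no face of $T$ of dimension less than $d-1$. Along this segment, membership in $X$ can change only at a wall in $\partial H$. At such a wall the segment passes from the inner side to the other side, so it leaves $X$. Thus the segment never enters $X$ from outside. As it ends in $X$, it lies in $X$.

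These pairs $(a',y)$ are dense in $O\times X$, and $X$ is closed. Hence $\conv(O\cup\{y\})\subset X$ for all $y\in X$. In particular, $a$ is interior to $X$, and so is the half-open segment $[a,y)$ for every $y\in X\setminus\{a\}$.

No point of $Y$ is interior to $X$, so a ray from $a$ meets $Y$ at most once. For $F,F'\in\partial H$, this gives
$$\conv(F\cup\{a\})\cap\conv(F'\cup\{a\})=\conv\bigl((F\cap F')\cup\{a\}\bigr).$$
No point of a facet $\sigma\notin H$ is interior to $X$ either, since the interior of $\sigma$ misses $X$. Therefore
$$\conv(F\cup\{a\})\cap\conv\sigma=\conv F\cap\conv\sigma=\conv(F\cap\sigma).$$
So the new facets and the remaining old ones form a geometric simplicial complex. Finally, the new facets lie in $X$, and a generic ray from $a$ leaves $X$ through $Y$. Their union is thus a closed dense subset of $X$, and equals $X$. \qed

\section{Concluding remarks}

$\bullet$ A set of $n$ points has only $2^{O(n\log n)}$ regular triangulations, by the sign pattern bound of~\cite{GP}. So although $T_0$ is regular, almost none of the triangulations $T_G$ are. Our construction does not decide Erickson's question, discussed in~\cite{NSW}, of whether a $4$-polytope with $n$ vertices can have $\Omega(n^2)$ nonsimplicial facets.

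$\bullet$ Let $s_d(n)$ be the number of all simplicial $d$-spheres with $n$ vertices. Nevo, Santos and Wilson asked whether $\log g_d(n)/\log s_d(n)$ tends to zero. By Theorem~\ref{Main}, for $d\ge3$ this ratio stays away from zero if and only if $s_d(n)=2^{O(n^{\lceil d/2\rceil})}$. Their question is thus reduced to the enumeration of abstract spheres.

$\bullet$ The colors $a_z$ in our construction are interior points. It would be interesting to know whether $n$ points in convex position in $\R^{2k-1}$ can also have $2^{\Omega(n^k)}$ triangulations, and whether the upper bound for even $d$ has a proof that avoids Theorem~\ref{GKS}.

\end{document}
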